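# Low-rank quantum tomography with single-qubit measurements needs $\tilde\Theta(dr^2/\varepsilon^4)$ copies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how many copies are needed to learn a rank-$r$ state on $n$ qubits to trace-norm error $\varepsilon$ with single-qubit measurements. Put $d=2^n$. For $r\ge2$ and $r/\varepsilon\le d^c$, where $c>0$ is an absolute constant, the answer is $\tilde\Theta(dr^2/\varepsilon^4)$. The upper bound uses nonadaptive Pauli measurements. The lower bound allows arbitrary product measurements chosen adaptively between copies. The algorithm repeatedly applies the known-design nuclear-norm estimator of Koltchinskii, Lounici and Tsybakov to operators that dominate the unknown state.

## 1. Introduction

A learner receives copies of an $n$-qubit state $\rho$ of rank at most $r$. It must output a state $\hat\rho$ with $\|\hat\rho-\rho\|_1\le\varepsilon$, with probability at least $2/3$.

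A *Pauli measurement* measures each qubit in the $X$, $Y$ or $Z$ basis and records all $n$ outcomes. A *product measurement* is any tensor product of single-qubit POVMs with finitely many outcomes. An *adaptive* learner chooses the measurement for each copy using the outcomes on earlier copies. This is the model of [3].

### Previous results

- **Arbitrary single-copy measurements.** The complexity is $\Theta(dr^2/\varepsilon^2)$ [8, 9]. Nayak and Zhou [15] proved the lower bound for adaptive learners.
- **Product measurements, full rank.** Yu [19] and Acharya, Dharmavarapu, Liu and Yu [2] proved the upper bound $O(10^n/\varepsilon^2)$. The lower bound is $\Omega(10^n/(\sqrt n\,\varepsilon^2))$ [3].
- **Product measurements, rank one.** Grewal, Gupta, He, Sen and Singhal [7] obtained the nearly optimal bound $\tilde O(d/\varepsilon^2)$. A follow-up, described in [6, §1.1], recovers the leading eigenvector of a mixed state with a spectral gap.
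- **Product measurements, rank $r\ge2$.** To our knowledge, the best upper bounds were $O(n3^nr^2/\varepsilon^2)$, due to Guţă, Kahn, Kueng and Tropp [8], and $O(5^nr/\varepsilon^2)$, which follows from the Frobenius bound in [2, 19]. For small rank, the best lower bound was the general $\Omega(dr^2/\varepsilon^2)$.

The low-rank problem is raised in [2]. Even for $r=2$, these bounds leave a gap between $2^n$ and $3^n$.

### New results

**Theorem 1.** There are absolute constants $C,\varepsilon_0>0$ such that the following holds whenever $r\ge2$, $0<\varepsilon\le\varepsilon_0$ and $n\ge C\log(r/\varepsilon)$.

**(a)** Nonadaptive Pauli measurements learn every state of rank at most $r$ from
$$O\!\left(\frac{dr^2}{\varepsilon^4}\,\log d\,\log^4(2r)\right)\quad\text{copies.}$$

**(b)** Every adaptive learner using product measurements needs
$$\Omega\!\left(\frac{dr^2}{\varepsilon^4\log(1/\varepsilon)}\right)\quad\text{copies.}$$

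Thus, at constant accuracy, Pauli measurements match arbitrary single-copy measurements up to logarithms. However, the exponent of $1/\varepsilon$ jumps from $2$ to $4$ as the rank goes from one to two.

Some restriction of the form $r/\varepsilon\le d^c$ is necessary. Part (a) fails for $r\ge d^{0.76}$, by [3] applied to $\lfloor\log r\rfloor$ qubits. Part (b) fails for $\varepsilon\le d^{-0.3}$, by [8]. Our constants are large and unoptimized, and we do not determine the complexity outside the range of Theorem 1. The following bound needs no such restriction.

**Theorem 2.** For all $1\le r\le d/2$ and $0<\varepsilon\le1$, nonadaptive Pauli measurements on $O(n\,d\,r^{2.78}/\varepsilon^4)$ copies suffice.

Both algorithms run in time $\mathrm{poly}(d,1/\varepsilon)$.

### The idea

Koltchinskii, Lounici and Tsybakov [11] observed that when the sampling design is known, one can replace the empirical quadratic form in penalized least squares by its expectation. For an isotropic design, the estimator becomes soft thresholding of a sample mean. A single operator-norm bound then controls both its error and its rank.

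Applied directly to Pauli data, such spectral methods cost $3^n$ [7, 8]. We instead apply the estimator to operators $S$ that dominate $\rho$ in the semidefinite order. The kernel of the estimate then carries little of $\rho$, and the rank bound makes that kernel large. We discard the kernel and repeat. Only the classical processing is sequential.

The lower bound uses a separate construction.

## 2. Tools

Logarithms and entropies are in base $2$, except for $\ln$. The norm $\|\cdot\|$ is the operator norm. Put
$$\ell=\lceil\log 2r\rceil,\qquad \gamma=1+1/\sqrt2,\qquad \delta=10^{-3}n^{-2}.$$

The first two parts of the next lemma are the thresholding argument of [11, §§5.1, 5.3].

**Lemma 3.** Let $S\succeq0$, let $\hat S$ be Hermitian with $\|\hat S-S\|\le\lambda$, and let $z\ge\lambda$. Define
$$\hat A=\arg\min_{A\succeq0}\big\{\|A\|_F^2-2\operatorname{tr}(\hat SA)+2z\|A\|_1\big\}=(\hat S-zI)_+,$$
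and let $G$ project onto $\ker\hat A$. Then:

1. The rank of $\hat A$ is at most the number of eigenvalues of $S$ exceeding $z-\lambda$.
2. $\|\hat A-S\|\le z+\lambda$.
3. If $0\preceq\sigma\preceq S$ and $\operatorname{rank}\sigma\le r$, then $\operatorname{tr}(\sigma G)\le r(z+\lambda)$.

*Proof.* Part 1 is Weyl's inequality. Since $\hat S\succeq-\lambda I$, we have $\|\hat A-\hat S\|\le z$, which gives part 2. For part 3, note that $G\sigma G\preceq GSG\preceq(z+\lambda)G$ and that $G\sigma G$ has rank at most $r$. ∎

The next two lemmas concern i.i.d. samples of a random Hermitian matrix $M$ of dimension $m\le d$. Eigenvalue truncation is a standard device; see [14].

**Lemma 4.** If $\|\mathbb EM^2\|\le v$, then $O(1+nv/\lambda^2)$ samples estimate $\mathbb EM$ to operator-norm error $\lambda$, with probability at least $1-\delta$.

*Proof.* Clip the eigenvalues of each sample to $[-L,L]$, where $L=2v/\lambda$, and average. Clipping changes a real number $t$ by at most $t^2/L$, so the bias is at most $\lambda/2$. By the matrix Bernstein inequality [17], an average of $N$ clipped samples is more than $\lambda/2$ from its mean with probability at most $2m\exp(-N\lambda^2/(14v))$. ∎

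**Lemma 5.** Suppose $M\succeq0$ and $\operatorname{tr}M\le1$. From $O(nm)$ samples one can compute $\tilde\Sigma\succeq I/(3m)$ with $\operatorname{tr}\tilde\Sigma\le1$, such that $\mathbb EM\preceq3\tilde\Sigma$ with probability at least $1-\delta$.

*Proof.* Put $A=\mathbb EM+I/m$. The matrix $A^{-1/2}(M+I/m)A^{-1/2}$ has mean $I$ and norm at most $2m$. By the matrix Chernoff inequality [17], the mean $\bar M$ of $N$ samples satisfies $\bar M+I/m\succeq A/2$, except with probability $me^{-N/(16m)}$. Take $\tilde\Sigma=(2\bar M+I/m)/3$. ∎

### Designs

A *design* consists of a set $T$ of $k$ qubits and a fixed Pauli basis for the other qubits. Measuring those other qubits gives an outcome $y$. Each qubit in $T$ is measured in an independent, uniformly random Pauli basis.

For an $n$-qubit operator $A$, write $A_y=\langle y|A|y\rangle$, an operator on $T$. Put $p_y=\operatorname{tr}\rho_y$.

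For $i\in T$, let $\sigma_i\in\{\pm X,\pm Y,\pm Z\}$ be the measured Pauli operator multiplied by its observed sign. For $F\subseteq T$, define the classical shadow [8, 10]
$$f_F=\bigotimes_{i\in F}\frac{I+3\sigma_i}{2},\qquad f=f_T.$$
If $\mathbf 1_y$ indicates the outcome $y$, then $\mathbb E[\mathbf 1_yf_F]$ is the marginal of $\rho_y$ on $F$.

Suppose $q_y\ge0$ and $\sum_yq_y\le1$. On the span of the blocks with $q_y>0$,
$$\rho\preceq\bigoplus_y\rho_y/q_y.\tag{1}$$
Indeed, if $v_y$ lies in block $y$, Cauchy–Schwarz gives $\|\rho^{1/2}\sum_yv_y\|^2\le\sum_y\|\rho^{1/2}v_y\|^2/q_y$.

We also need a variance bound with base smaller than $2$. The first such bound is in [1], and the constant $\gamma$ is reported in [16]. We include a proof.

**Lemma 6.** For any state on $T$ and any matrix $O$, we have $\mathbb E|\operatorname{tr}(Of)|^2\le\gamma^k\|O\|_F^2$. Consequently, $\mathbb E[fAf]\preceq\gamma^k(\operatorname{tr}A)I$ for $A\succeq0$.

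*Proof.* Regard $f$ as a real vector in the orthonormal Pauli basis. Condition on the bases and outcomes of all qubits but one. If that qubit has conditional Bloch vector $u$, its factor has second-moment matrix
$$\frac12\begin{pmatrix}1&u^\top\\u&3I_3\end{pmatrix}.$$
The largest eigenvalue is $1+\frac12\sqrt{1+|u|^2}\le\gamma$. By induction, the second-moment matrix of $f$ is at most $\gamma^kI$. This proves the first claim. For the second, diagonalize $A$ and apply the first claim to rank-one matrices $O$. ∎

## 3. Halving a subspace

We first use the designs of [7], which measure a prefix of the qubits in the $Z$ basis. In Propositions 7 and 11, the input projector $\Pi$ may depend on earlier data. The measurements do not depend on $\Pi$.

**Proposition 7.** Let $0\le j\le n-\ell$ be an integer, $k=j+\ell$, and $\lambda>0$. Let $\Pi$ be a nonzero projector of rank at most $d2^{-j}$. From
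$$O\big(n(2^{n-k}+\gamma^kd2^{-j}/\lambda^2)\big)$$
copies one can compute, with probability at least $1-2\delta$, a projector $\Pi'\preceq\Pi$ such that
$$\operatorname{rank}\Pi'\le d2^{-j-1},\qquad \operatorname{tr}\rho(\Pi-\Pi')\le2r\lambda.$$
If $k=n$, one also obtains $\hat A\succeq0$ with $\|\hat A-\Pi\rho\Pi\|_1\le4r\lambda$.

*Proof.* Let $T$ be the last $k$ qubits, and measure the others in the $Z$ basis. Apply Lemma 5 to $|y\rangle\langle y|$. This gives positive numbers $\tilde p_y$ summing to one, with $p_y\le3\tilde p_y$.

Put $R=\operatorname{tr}\Pi$ and $q_y=\frac12(\tilde p_y+\operatorname{tr}\Pi_y/R)$. On fresh copies, form
$$M=|y\rangle\langle y|\otimes f/q_y.$$
Its mean is $S=\bigoplus_y\rho_y/q_y$. By (1), $S\succeq\rho$. Also $\operatorname{rank}S\le r2^{n-k}\le d2^{-j-1}$.

Lemma 6, applied conditionally on $y$, gives
$$\|\mathbb E(\Pi M\Pi)^2\|\le\|\mathbb E[M\Pi M]\|\le\max_y\frac{\gamma^kp_y\operatorname{tr}\Pi_y}{q_y^2}\le12\gamma^kR.$$

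Estimate $\Pi S\Pi$ to error $\lambda$ by Lemma 4. Apply Lemma 3 on the range of $\Pi$, with $z=\lambda$ and $\sigma=\Pi\rho\Pi$. The support projector $\Pi'$ of $\hat A$ has the required properties.

If $k=n$, then $S=\rho$. In that case $\hat A-\Pi\rho\Pi$ has rank at most $2r$ and norm at most $2\lambda$. ∎

**Corollary 8.** Let $0\le j_0\le n-\ell$ be an integer. Suppose we know a projector $\Pi_0$ of rank at most $d2^{-j_0}$ with $\operatorname{tr}\rho(I-\Pi_0)\le\varepsilon^2/128$. Then
$$O\!\left(\frac{ndr^2}{\varepsilon^4}\Big(1+\gamma^\ell(\gamma/2)^{j_0}\Big)\right)$$
further copies suffice to learn $\rho$, with failure probability at most $2n\delta$.

*Proof.* Apply Proposition 7 successively for $j=j_0,\dots,n-\ell$, with
$$\lambda_j=\frac{\varepsilon^2}{512\,r\,(j-j_0+1)^2}.$$
The series $\sum_{i\ge0}(\gamma/2)^i(i+1)^4$ converges, which gives the stated number of copies.

The additional mass lost is at most $\sum_j2r\lambda_j\le\varepsilon^2/128$. Hence the input $\Pi$ to the last step satisfies
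$$\|\rho-\Pi\rho\Pi\|_1\le2\sqrt{\operatorname{tr}\rho(I-\Pi)}\le\varepsilon/4,$$
by the gentle measurement inequality. It follows that $\|\hat A-\rho\|_1\le\varepsilon/2$. Output $\hat A/\operatorname{tr}\hat A$; normalization at most doubles the error. ∎

**Proof of Theorem 2.** Take $j_0=0$ and $\Pi_0=I$, and use $\gamma^\ell\le(4r)^{0.78}$. ∎

Since $\gamma(\gamma/2)^4<1$, starting from $j_0=4\ell$ removes the extra power of $r$. It remains to achieve this initial reduction with $\tilde O(dr^2/\varepsilon^4)$ copies.

## 4. The initial reduction

### 4.1 A biased shadow

The shadow $f$ has $\operatorname{tr}f^2=5^k$. Lemma 3 needs only a mean that dominates the state. This freedom lets us replace $5^k$ by $4^k$. Define
$$g=(2/3)^k\sum_{F\subseteq T,\ |F|\ge k/2}f_F\otimes I_{T\setminus F},\qquad \beta=\frac{\sqrt8}{3}<1.$$

**Lemma 9.** For every outcome, $\operatorname{tr}g^2\le4^k$. For every state $\omega$ on $T$,
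$$\mathbb Eg\succeq\omega/2,\qquad \operatorname{tr}\mathbb Eg\le2^k\beta^k.$$

*Proof.* Let $\mathbf F$ contain each element of $T$ independently with probability $1/3$. Then $\Pr[\mathbf F=F]=(2/3)^k2^{-|F|}$. Expanding the tensor products gives
$$g=\sum_{A\subseteq T}\Pr\big[\,|\mathbf F|\ge k/2\ \big|\ A\subseteq\mathbf F\,\big]\prod_{i\in A}\sigma_i.$$
These $2^k$ Pauli products are orthogonal, each has squared Frobenius norm $2^k$, and the coefficients lie in $[0,1]$. Hence $\operatorname{tr}g^2\le4^k$. Moreover,
$$2^{-k}\operatorname{tr}g=\Pr[|\mathbf F|\ge k/2]\le2^{-k/2}\,\mathbb E2^{|\mathbf F|}=\beta^k.$$

Averaging $\omega$ over the $4^{k-|F|}$ Pauli conjugations on $T\setminus F$ gives $\omega_F\otimes I/2^{k-|F|}$. Keeping only the identity conjugation shows that $\omega_F\otimes I\succeq2^{-(k-|F|)}\omega$. Therefore
$$\mathbb Eg\succeq\sum_{|F|\ge k/2}(2/3)^{|F|}(1/3)^{k-|F|}\,\omega\succeq\omega/2.\qquad∎$$

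### 4.2 A design with large conditional entropy

For the rest of this section, $k=\lfloor n/32\rfloor$. Fix disjoint sets $T_1,\dots,T_{32}$ of $k$ qubits each.

For $1\le i\le32$ and $b\in\{X,Z\}^{32}$, design $(i,b)$ takes $T=T_i$. For $h\ne i$, it measures every qubit of $T_h$ in basis $b_h$. Leftover qubits are measured in the $Z$ basis. The number of these designs is an absolute constant.

**Lemma 10.** Let $\tau$ be a state with von Neumann entropy $H(\tau)=n-J$. For some design, the classical–quantum state $\bigoplus_y\tau_y$ satisfies $k-H(T\mid y)\le J/16$.

*Proof.* We use the uncertainty relation of Berta et al. [5]. For a $k$-qubit register $T$ and any other register $E$, the outcomes of measuring all of $T$ in the $X$ or $Z$ basis satisfy
$$H(X\mid E)+H(Z\mid E)\ge k+H(T\mid E).$$

Let $D_{i,b}$ be the value of $k-H(T\mid y)$ for design $(i,b)$. It does not depend on $b_i$. Choose $b$ uniformly, and let $\tau^{(i)}$ be $\tau$ with $T_1,\dots,T_i$ dephased in the bases $b_1,\dots,b_i$.

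Apply the uncertainty relation to $\tau^{(i-1)}$, with $E$ the complement of $T_i$:
$$\mathbb E_{b_i}H(\tau^{(i)})-H(\tau^{(i-1)})\ge\tfrac12\big(k-H(T_i\mid E)_{\tau^{(i-1)}}\big)\ge\tfrac12D_{i,b}.$$
The second inequality is data processing on $E$. Average over $b$ and sum over $i$. The total entropy increase is at most $J$, so $\sum_i\mathbb E_bD_{i,b}\le2J$. ∎

### 4.3 Excluding a constant fraction of a subspace

**Proposition 11.** Let $0<\lambda\le1$. Let $\Pi$ be a projector of rank $R=d2^{-J}$, where
$$2^{J/2+11}\beta^k\le\lambda.\tag{2}$$
From $O(nd/\lambda^2)$ copies one can compute, with probability at least $1-2\delta$, a projector $G$ such that
$$\operatorname{tr}(\Pi G)\ge R/8,\qquad \operatorname{tr}(\rho G)\le6r\lambda.$$

*Proof.* Collect data for every design of §4.2. Use only the data for the design that Lemma 10 supplies for $\tau=\Pi/R$.

Put $t_y=\operatorname{tr}\tau_y$ and $K=2^{J/2+8}$. Blocks with $t_y=0$ are discarded: all operators constructed below are zero there.

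Apply Lemma 5 to $|y\rangle\langle y|\otimes g^2/4^k$. This gives a block-diagonal $\tilde\Sigma\succeq0$ with
$$\operatorname{tr}\tilde\Sigma\le1,\qquad \mathbb E[\mathbf 1_yg^2]\preceq3\cdot4^k\,\tilde\Sigma_y.\tag{3}$$

*Step 1: remove directions of large variance.* Define the spectral projectors
$$P'_y=\mathbf 1[\tau_y\le Kt_y2^{-k}],\qquad P''_y=\mathbf 1[\tilde\Sigma_y\le8Kt_y2^{-k}].$$
Let $P_y$ project onto the intersection of their ranges, and put $P=\bigoplus_yP_y$. We claim that $\operatorname{tr}(\tau P)\ge3/4$.

Let $\tau_{y,a}$ be the eigenvalues of $\tau_y$. Lemma 10 says that
$$\sum_{y,a}\tau_{y,a}\log\frac{\tau_{y,a}}{t_y2^{-k}}\le J/16.$$
Since $x\log x\ge-1$, the negative terms sum to at least $-1$. Thus
$$\sum_y\operatorname{tr}\tau_y(I-P'_y)\le\frac{J/16+1}{\log K}=\frac18.$$
Also,
$$\operatorname{rank}(P'_y-P_y)\le\operatorname{rank}(I-P''_y)\le\frac{\operatorname{tr}\tilde\Sigma_y}{8Kt_y2^{-k}}.$$
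On the range of $P'_y$ we have $\tau_y\preceq Kt_y2^{-k}I$. Hence $\sum_y\operatorname{tr}\tau_y(P'_y-P_y)\le1/8$, proving the claim.

Let $U=\mathbf 1[P\Pi P\ge1/2]$. The matrix $P\Pi P$ has rank at most $R$, norm at most $1$, and trace at least $3R/4$. Consequently,
$$\operatorname{rank}U\ge R/2,\qquad U\preceq P,\qquad U\Pi U\succeq U/2.\tag{4}$$
Since $U\preceq2P\Pi P$, we also have
$$\|U_y\|\le2RKt_y2^{-k}.\tag{5}$$

*Step 2: estimate a dominating operator.* On fresh copies, form $M=|y\rangle\langle y|\otimes g/t_y$, and let $S=\mathbb EM$. Lemma 9, (1) and (5) give
$$USU\succeq U\rho U/2,\qquad \operatorname{tr}(USU)\le\sum_y\frac{\|U_y\|}{t_y}\,p_y2^k\beta^k\le2RK\beta^k.\tag{6}$$
By (3) and (5),
$$\mathbb E[MUM]=\bigoplus_y\frac{\mathbb E[\mathbf 1_y\,gU_yg]}{t_y^2}\preceq\bigoplus_y\frac{6RK2^k}{t_y}\tilde\Sigma_y.$$
Compress this inequality by $U$, and use $U\preceq P$ and $P_y\preceq P''_y$. The result is
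$$\|\mathbb E(UMU)^2\|\le48RK^2=48\cdot2^{16}d.$$
So Lemma 4 estimates $USU$ to error $\lambda$ from $O(nd/\lambda^2)$ copies.

*Step 3: threshold.* Apply Lemma 3 on the range of $U$, with $z=2\lambda$ and $\sigma=U\rho U/2$. Its kernel projector $G\preceq U$ satisfies $\operatorname{tr}(\rho G)\le6r\lambda$. By (2) and (6),
$$\operatorname{rank}\hat A\le2RK\beta^k/\lambda\le R/4.$$
By (4), $G$ has rank at least $R/4$, and $\operatorname{tr}(\Pi G)\ge R/8$. ∎

### 4.4 Proof of Theorem 1(a)

The projectors $G$ need not commute. We combine them using the potential from the matrix multiplicative weights method [4].

Put $\lambda=\varepsilon^2/(2^{21}r\ell)$. If $C$ is large enough, the hypothesis $n\ge C\log(r/\varepsilon)$ gives $5\ell\le n$, and it gives (2) for every $J\le9\ell$.

Start with $B=0$, and write $\Phi=\operatorname{tr}2^{-B}$. While $\Phi>d2^{-5\ell}$, perform the following round.

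Eigenvalues of $B$ that are at least $5\ell+1$ contribute less than $\Phi/2$. Hence, for some integer $0\le j\le5\ell$, the projector $\Pi=\mathbf 1[j\le B<j+1]$ has rank $R$ satisfying
$$R2^{-j}\ge\Phi/(12\ell).$$
In particular, $R\ge d2^{-9\ell}$. Apply Proposition 11 to $\Pi$ with fresh data, and replace $B$ by $B+G$.

The Golden–Thompson inequality gives
$$\operatorname{tr}2^{-B-G}\le\operatorname{tr}\big(2^{-B}(I-G/2)\big)\le\Phi-2^{-j-2}\operatorname{tr}(\Pi G)\le\Big(1-\frac1{384\ell}\Big)\Phi.$$
The process therefore stops within $1400\ell^2$ rounds.

When it stops, put $\Pi_0=\mathbf 1[B\le\ell]$. Then
$$\operatorname{rank}\Pi_0\le2^\ell\Phi\le d2^{-4\ell},\qquad \operatorname{tr}\rho(I-\Pi_0)\le\frac{\operatorname{tr}(\rho B)}{\ell}\le8400\,\ell r\lambda\le\frac{\varepsilon^2}{128}.$$
Finish by Corollary 8 with $j_0=4\ell$.

The total number of copies is $O(\ell^2nd/\lambda^2)=O(n\ell^4dr^2/\varepsilon^4)$. The failure probability is at most $(2800\ell^2+2n)\delta<1/3$. No measurement depends on an input projector, so the data for all $1400\ell^2$ possible rounds and for Corollary 8 can be collected in advance. ∎

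## 5. The lower bound

We tilt a known subspace by an angle $\theta$ of order $\varepsilon$. The subspace is chosen so that every product measurement nearly misses the first-order effect of the tilt. Mixing in one random pure state then masks the second-order effect. This leaves about $\theta^4/r$ information per copy.

Refining a measurement can only help the learner, so we assume all POVM elements have rank one. A product measurement is then described by $\mu=\bigotimes_i\mu_i$, where $\mu_i$ is a probability measure on unit vectors in $\mathbb C^2$ satisfying
$$\int|x\rangle\langle x|\,d\mu_i=I/2.\tag{7}$$
The outcome has density $d\langle x|\rho|x\rangle$ with respect to $\mu$.

### 5.1 The hard states

**Lemma 12.** Let $\phi=(|001\rangle+|010\rangle+|100\rangle)/\sqrt3$. There is $\kappa<1$ such that every three-qubit product measure satisfying (7) has
$$\int\sqrt8\,|\langle x|\phi\rangle|\,d\mu\le\kappa.$$

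*Proof.* By Cauchy–Schwarz, the integral is at most $1$. Its supremum is attained, because the probability measures satisfying (7) form a weakly compact set.

Suppose the supremum is $1$. Then $8|\langle x|\phi\rangle|^2=1$ throughout the support of some $\mu$. Take a point of that support, with Bloch vectors $u_1,u_2,u_3$.

Integrating out two qubits gives $1+(u_i)_z/3=1$. Thus all three vectors lie in the equatorial plane. Integrating out one qubit then gives $1+\frac23u_i\cdot u_j=1$ for $i\ne j$. But a plane cannot contain three pairwise orthogonal unit vectors. ∎

Put $s=r-1$, $t=\lfloor n/6\rfloor$ and $\theta=16C_1\varepsilon$, where $C_1\ge1$ is the absolute constant in (F2) below. For small enough $\varepsilon_0$ and large enough $C$,
$$\theta\le\tfrac12,\qquad s\le\sqrt d,\qquad \kappa^t\le\theta^3,\qquad n^4/d\le\theta^4/s.\tag{8}$$

For $1\le j\le s$, let $v_j=\phi^{\otimes t}\otimes e_j$, where the $e_j$ are orthonormal vectors on the remaining qubits. Write $V=(v_1,\dots,v_s)$ and $Q=I-VV^*$.

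Independently choose a uniform unit vector $\psi\in\mathbb C^d$ and uniform unit vectors $w_1,\dots,w_s$ in the range of $Q$. Put $W=(w_1,\dots,w_s)$ and
$$\rho=\frac12\psi\psi^*+\frac1{2s}\sum_{j=1}^su_ju_j^*,\qquad u_j=\sqrt{1-\theta^2}\,v_j+\theta w_j.$$
This is a state of rank at most $r$. We reveal $\psi$ to the learner.

We use two standard facts, with absolute constants $c_1>0$ and $C_1$.

- **(F1)** If a real function $F(\psi,W)$ is $L$-Lipschitz in the Euclidean norm, then $\Pr[F\ge\mathbb EF+z]\le\exp(-c_1dz^2/L^2)$. This is concentration on a product of spheres [12].
- **(F2)** $\Pr[\|W\|\le C_1]\ge5/6$. This follows from the norm bound for matrices with independent subgaussian rows [18, Theorem 5.39].

### 5.2 Information from one copy

Let $\bar\rho=\mathbb E_W\rho$. Let $\mathrm{KL}_\mu$ be the relative entropy, in nats, of the outcome law of $\rho$ with respect to that of $\bar\rho$ under $\mu$.

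**Lemma 13.** $\ \mathbb E_{\psi,W}\sup_\mu\mathrm{KL}_\mu=O(\theta^4\log(1/\theta)/s)$.

*Proof. Step 1: a fixed measurement.* Define nonnegative functions of $x$ by
$$a^2=d\langle x|\rho|x\rangle,\quad b^2=d\langle x|\bar\rho|x\rangle,\quad \zeta=d|\langle x|\psi\rangle|^2,\quad \nu=\frac ds\sum_j|\langle x|v_j\rangle|^2.$$
Lemma 12, with Cauchy–Schwarz on the last $n-3t$ qubits, gives
$$\int\sqrt\nu\,d\mu\le\kappa^t\le\theta^3.\tag{9}$$

Put $\alpha=d\,\mathbb E|\langle x|w_j\rangle|^2=(d-s\nu)/(d-s)$. Then $1-\nu\le\alpha\le2$, so
$$b^2=\tfrac12\big(\zeta+(1-\theta^2)\nu+\theta^2\alpha\big)\ge\tfrac12\big(\zeta+\nu/2+\theta^2\big).\tag{10}$$

By phase invariance, the terms of $|\langle x|u_j\rangle|^2$ that are linear and quadratic in $w_j$ are uncorrelated. Also $\operatorname{Var}(d|\langle x|w_j\rangle|^2)\le\alpha^2$. Independence over $j$ gives
$$\mathbb E_W(a^2-b^2)^2\le\frac{2\theta^2\nu\alpha+\theta^4\alpha^2}{4s}\le\frac{\theta^2\nu+\theta^4}{s}.$$
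Divide by (10), and use $\nu/2+\theta^2\ge\sqrt2\,\theta\sqrt\nu$:
$$\mathbb E_W\frac{(a^2-b^2)^2}{b^2}\le\frac1s\left(\sqrt2\,\theta\sqrt\nu+\frac{2\theta^4}{\zeta+\theta^2}\right).$$
For fixed $x$, the variable $\zeta/d$ has law $\mathrm{Beta}(1,d-1)$. Thus $\zeta$ has density at most $1$, and $\mathbb E(\zeta+\theta^2)^{-1}\le1+\ln(1+\theta^{-2})$. Together with (9), this yields
$$\mathbb E_{\psi,W}\int\frac{(a^2-b^2)^2}{b^2}\,d\mu=O\!\left(\frac{\theta^4\log(1/\theta)}s\right).\tag{11}$$

*Step 2: a Lipschitz upper bound.* Define
$$h(a,b)=|a-b|\min\{1+a/b,\ 3\sqrt n\},\qquad L_\mu=\|h(a,b)\|_{L^2(\mu)}.$$
The function $h^2$ is at most the integrand in (11). Hence (11) also bounds $\mathbb EL_\mu^2$.

We claim that $\mathrm{KL}_\mu\le L_\mu^2$. Write $\mathrm{KL}_\mu=\int b^2\varphi(a/b)\,d\mu$, where $\varphi(u)=u^2\ln u^2-u^2+1$. By (8) and (10), $a/b\le d$.

For all $u\ge0$ we have $\varphi(u)\le(u^2-1)^2$. For $u\le2$ this is at most $9(u-1)^2$. For $2\le u\le d$,
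$$\varphi(u)\le u^2\ln u^2\le9n(u-1)^2.$$
These inequalities prove the claim.

The function $h$ is $O(n)$-Lipschitz on $a\ge0$, $b>0$, as one sees by differentiating its two pieces. Write $\rho=\Psi\Psi^*$, where $\Psi$ has columns $\psi/\sqrt2$ and $u_j/\sqrt{2s}$. Then $a=\sqrt d\,\|\Psi^*x\|$. For two choices of $(\psi,W)$, condition (7) gives
$$\|a-a'\|_{L^2(\mu)}\le\|\Psi-\Psi'\|_F.$$
Similarly, $\|b-b'\|_{L^2(\mu)}\le\|\psi-\psi'\|$. Therefore $L_\mu$ is $O(n)$-Lipschitz in $(\psi,W)$.

*Step 3: all measurements at once.* We use a union bound over measurements, in the spirit of Lowe and Nayak [13].

The quantity $L_\mu^2$ is affine in each $\mu_i$, and (7) consists of four real linear equations. So the supremum may be restricted to measures $\mu_i$ with at most four atoms. Such product measures are described by $20n$ real parameters in $[-1,1]$.

Both $a$ and $b$ are bounded by $\sqrt d$ and are $\sqrt d$-Lipschitz in $x$. Hence $L_\mu^2$ is $d^{O(1)}$-Lipschitz in these parameters, uniformly in $(\psi,W)$. A fixed net of $e^{O(n^2)}$ measurements therefore approximates the supremum to within $1/d$.

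Apply (F1), take a union bound over the net, and integrate the tail. This gives
$$\mathbb E\sup_\mu L_\mu^2\le2\sup_\mu\mathbb EL_\mu^2+O(n^4/d).$$
The lemma follows from (8) and (11). ∎

### 5.3 Proof of Theorem 1(b)

Let $\mathcal T$ be the transcript of a successful learner using $N$ copies, including its random seed. At each step, compare the outcome law with that of $\bar\rho$ under the same measurement. This reference law depends only on $\psi$ and the past. The chain rule and Lemma 13 give
$$I(W;\mathcal T\mid\psi)\le N\,\mathbb E\sup_\mu\mathrm{KL}_\mu=O\!\left(\frac{N\theta^4\log(1/\theta)}s\right).\tag{12}$$

For the other direction, observe that
$$Q\big(\rho-\tfrac12\psi\psi^*\big)V=\frac{\theta\sqrt{1-\theta^2}}{2s}\,W.$$
Substituting $\hat\rho$ for $\rho$ defines an estimate $\hat W$. Whenever the learner succeeds, $\|\hat W-W\|_1\le4s\varepsilon/\theta=s/(4C_1)$. By (F2), the event
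$$\mathcal E=\big\{\|W\|\le C_1,\ \|\hat W-W\|_1\le s/(4C_1)\big\}$$
has probability at least $1/2$.

Now fix any value of $\hat W$, and suppose some $W_0$ with unit columns satisfies these two conditions. Every other such $W$ satisfies
$$\|W-W_0\|_F^2\le\|W-W_0\|\,\|W-W_0\|_1\le s,$$
and hence $\operatorname{Re}\operatorname{tr}(W_0^*W)\ge s/2$. The left side of this last inequality has mean zero and is $\sqrt s$-Lipschitz in $W$. By (F1), $\mathcal E$ would have probability at most $e^{-c_1ds/4}$ if $W$ were independent of $(\psi,\mathcal T)$.

Data processing for the indicator of $\mathcal E$ now gives
$$I(W;\mathcal T\mid\psi)\ge c_1ds/8-\ln2.$$
Combining this with (12),
$$N=\Omega\!\left(\frac{ds^2}{\theta^4\log(1/\theta)}\right)=\Omega\!\left(\frac{dr^2}{\varepsilon^4\log(1/\varepsilon)}\right).\qquad∎$$
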